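\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathptmx}
\usepackage[textwidth=17cm,textheight=24.5cm,centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\ea{\mathbf e_1}
\def\eb{\mathbf e_2}

\begin{document}

\title[]{Pointwise convergence of double ergodic averages along polynomials of equal degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P,Q$ be integer polynomials of the same degree such that $1,P,Q$ are linearly independent, and let $T,S$ be commuting measure preserving transformations. We prove that for bounded $f$ and $g$ the averages
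\[
\frac1N\sum_{n=1}^N f(T^{P(n)}x)g(S^{Q(n)}x)
\]
converge almost everywhere, provided that the continuous part of the spectral measure of $f$ under $T$, or of $g$ under $S$, gives no mass to the Liouville numbers. The main step is a bilinear Weyl inequality for polynomials of equal degree.
\end{abstract}

\maketitle

\section{Introduction}
In this paper a {\bf system} $(X,\X,\mu,T_1,\ldots,T_k)$ consists of a probability space and commuting invertible measure preserving transformations of it.

Given a system $(X,\X,\mu,T,S)$, polynomials $P,Q\in\Z[n]$ and $f,g\in L^\infty(\mu)$, consider
\begin{equation}\label{eq:avg}
A_N(f,g)(x)=\frac1N\sum_{n=1}^N f(T^{P(n)}x)g(S^{Q(n)}x).
\end{equation}
The Furstenberg--Bergelson--Leibman conjecture (see \cite[Question 9]{Ber} and \cite{BL}) predicts that these averages converge almost everywhere. Its first bilinear case was settled by Bourgain in 1990.

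\begin{thm}
$($\cite{Bou90}$)$ If $T=S$ and $P,Q$ are linear, then the averages \eqref{eq:avg} converge $\mu$-a.e.
\end{thm}

Krause, Mirek and Tao \cite{KMT} treated $T=S$, $P(n)=n$ and $\deg Q\ge2$. Their theorem was extended by Kosz, Mirek, Peluse, Wan and Wright.

\begin{thm}\label{thm:KMPWW}
$(${\em a special case of} \cite[Theorem 1.3]{KMPWW}$)$ If $\deg P\ne\deg Q$, then the averages \eqref{eq:avg} converge $\mu$-a.e.
\end{thm}

Both papers rest on a multilinear Weyl inequality, and its proof needs the degrees to be distinct. The problem of equal degrees was put forward by Xiao \cite{Xiao}; see also \cite[Problem 4]{FK}. Xiao solved a non-polynomial version of it.

\begin{thm}
$($\cite[Theorem 1.4]{Xiao}$)$ Let $1<c<2$ and $\alpha,\beta\in\R\setminus\{0\}$. If $T=S$ and $P(n),Q(n)$ are replaced by $\lfloor\alpha n^c\rfloor,\lfloor\beta n^c\rfloor$, then the averages \eqref{eq:avg} converge $\mu$-a.e.
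\end{thm}

We treat genuine polynomials of equal degree, such as $n^2$ and $n^2+n$, and two commuting transformations. For such pairs the limit in norm was identified by Frantzikinakis and Kuca \cite{FrKu}. Write $\sigma_{f,T}$ for the spectral measure of $f$ under $T$, and $\sigma^{\rm c}_{f,T}$ for its continuous part. For $\gamma>0$, let $\mathcal L_\gamma$ be the set of irrational $t\in\T=\R/\Z$ such that
\[
\|qt\|<\exp\bigl(-\exp((\log q)^\gamma)\bigr)\quad\text{for infinitely many }q\in\N.
\]
Every element of $\mathcal L_\gamma$ is a Liouville number, so $\mathcal L_\gamma$ has Hausdorff dimension zero.

\begin{thm}\label{thm:main}
Let $P,Q\in\Z[n]$ have the same degree, and suppose that $1,P,Q$ are linearly independent. There is $\gamma>0$ with the following property. Let $(X,\X,\mu,T,S)$ be a system and let $f,g\in L^\infty(\mu)$ satisfy
\begin{equation}\label{eq:hyp}
\sigma^{\rm c}_{f,T}(\mathcal L_\gamma)=0\qquad\text{or}\qquad\sigma^{\rm c}_{g,S}(\mathcal L_\gamma)=0.
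\end{equation}
Then the averages \eqref{eq:avg} converge for $\mu$-a.e.\ $x\in X$.
\end{thm}

Condition \eqref{eq:hyp} restricts only one of the two transformations and asks for no rate of mixing. It holds for all $f$ and $g$ if the continuous spectrum of $T$ is absolutely continuous, or merely gives no mass to sets of dimension zero. By Fubini's theorem, it also holds when $T$ is the time-$\tau$ map of an arbitrary measurable flow on a Lebesgue space, for almost every $\tau$.

Theorem~\ref{thm:main} falls short of the conjecture for \eqref{eq:avg} in two ways. We do not treat the case where both continuous spectral measures charge $\mathcal L_\gamma$, and we do not treat proportional polynomials.

The theorem follows from Theorem~\ref{thm:weyl}, a bilinear Weyl inequality for equal degrees, which involves no Diophantine assumption. We prove it by the degree lowering method of Peluse and Prendiville \cite{PP}. The closest earlier work is that of Kravitz, Kuca and Leng \cite{KKL2}, who lowered the degree of box norms for $P=Q$ in order to study polynomial corners. The idea of analyzing nilsequences along a polynomial in such problems comes from \cite{PSS,KKL2}. Our deep inputs are the box norm estimate of \cite{KKL1}, the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, and the equidistribution theorem of Leng \cite{Leng}.

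\medskip
\noindent\textbf{Structure of the paper.}
In Section~2 we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:weyl}, which is stated and proved in Section~3. The three appendices contain what we need about exponential sums, box norms and nilsequences.

\medskip
\noindent\textbf{Notation.}
We put $[N]=\{1,\ldots,N\}$, $\Z_M=\Z/M\Z$, $e(t)=\exp(2\pi it)$ and $e_M(t)=e(t/M)$. The distance from $t$ to $\Z$ is $\|t\|$. Complex conjugation is denoted by $\mathcal C$, and $\ea,\eb$ is the standard basis of the plane. On a finite set, $\E$ is the average, and $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$ refer to the uniform probability measure. For $f:\Z_M^2\to\C$ and for a real polynomial $\phi(z)=\sum_j\phi_jz^j$, we write
\[
\widehat f(\xi,\eta)=\E_{x,y}f(x,y)e_M(-\xi x-\eta y),\qquad
\|\phi\|_{[N]}=\max_{j\ge1}N^j\|\phi_j\|.
\]
The positive constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on $P$ and $Q$.

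Replacing $f,g$ by $f\circ T^{P(0)},g\circ S^{Q(0)}$, we assume from now on that $P(0)=Q(0)=0$. The common degree of $P,Q$ is $d\ge2$, and their leading coefficients are $\alpha,\beta$. Fix $C_0\in\N$ with $|P(n)|+|Q(n)|\le C_0n^d$ on $\N$. To each $N$ we attach a prime
\[
M\in[4C_0N^d,8C_0N^d].
\]

\section{Reduction to Theorem~\ref{thm:weyl}}
Let $C_1$ be a constant for which Theorem~\ref{thm:weyl} holds both for $(P,Q)$ and for $(Q,P)$, and put $\gamma=1/(2C_1)$. Fix a system $(X,\X,\mu,T,S)$ and a $1$-bounded function $g$. For $l\in\N$, set
\[
E_l=\bigl\{t\in\T:\|qt\|\ge l^{-1}\exp\bigl(-\exp((\log q)^\gamma)\bigr)\text{ for all }q\in\N\bigr\}.
\]
These closed sets increase with $l$, and their union contains every irrational number outside $\mathcal L_\gamma$.

\subsection{Decay away from the Liouville spectrum}
\begin{lemma}\label{lem:decay}
Assume Theorem~\ref{thm:weyl}. If $f\in L^2(\mu)$ and $\sigma_{f,T}$ is supported on some $E_l$, then for all large $N$,
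\[
\|A_N(f,g)\|_{L^1(\mu)}\lesssim(\log N)^{-2}\|f\|_{L^2(\mu)}.
\]
\end{lemma}
\begin{proof}
Normalize $\|f\|_{L^2(\mu)}=1$. Take $\delta=(\log N)^{-2}$, and let $K_1$ and $\mathfrak M$ be as in Theorem~\ref{thm:weyl}. Then $K_1=N^{o(1)}$ and $(\log K_1)^\gamma\lesssim(\log\log N)^{1/2}$. Hence, for large $N$, we have $\|qt\|\ge N^{-1/4}$ for all $t\in E_l$ and $1\le q\le K_1$. It follows that
\begin{equation}\label{eq:dist}
\operatorname{dist}(E_l,\mathfrak M)\ge N^{-1/2}.
\end{equation}

Identify $\Z_M$ with $[M]$. For $\omega\in X$, put $f_\omega(x,y)=f(T^xS^y\omega)$ and $g_\omega(x,y)=g(T^xS^y\omega)$. If $x,y\in(M/4,3M/4)$, the average \eqref{eq:cyclic} satisfies $A(f_\omega,g_\omega)(x,y)=A_N(f,g)(T^xS^y\omega)$. Therefore
\[
\|A_N(f,g)\|_{L^1(\mu)}\lesssim\int_X\|A(f_\omega,g_\omega)\|_1\,d\mu(\omega).
\]
Let $f'_\omega$ be the part of the Fourier expansion of $f_\omega$ with $\xi/M\in\mathfrak M$. Theorem~\ref{thm:weyl}, applied to $f_\omega-f'_\omega$, gives
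\[
\|A(f_\omega,g_\omega)\|_1\le\delta\|f_\omega\|_2+\|f'_\omega\|_2.
\]
The first term has integral at most $\delta$. For the second, the spectral theorem and \eqref{eq:dist} give
\[
\int_X\|f'_\omega\|_2^2\,d\mu(\omega)
=\int_{E_l}\sum_{\xi/M\in\mathfrak M}\bigl|\E_{x\in[M]}e((t-\xi/M)x)\bigr|^2\,d\sigma_{f,T}(t)
\lesssim\frac{N^{1/2}}M.
\]
This proves the lemma.
\end{proof}

\subsection{Deduction of Theorem~\ref{thm:main}}
We use Bourgain's polynomial ergodic theorem in the following form.

\begin{thm}\label{thm:one}
$($\cite{Bou89,MT}$)$ For any system $(Y,\mathcal Y,\nu,T_1,T_2)$, any $P_1,P_2\in\Z[n]$ and any $F\in L^2(\nu)$, the averages $\E_{n\in[N]}F(T_1^{P_1(n)}T_2^{P_2(n)}y)$ converge $\nu$-a.e. The associated maximal operator is bounded on $L^2(\nu)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By symmetry, suppose that $\sigma^{\rm c}_{f,T}(\mathcal L_\gamma)=0$. Fix $\lambda>1$ and put $N_j=\lfloor\lambda^j\rfloor$. Let $\mathcal V$ be the space of $F\in L^2(\mu)$ for which $A_{N_j}(F,g)$ converges almost everywhere. Since $|A_N(F,g)|\le\E_{n\in[N]}|F|\circ T^{P(n)}$, the maximal inequality shows that $\mathcal V$ is closed.

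If $F\circ T=e(t)F$, then
\[
A_N(F,g)(x)=F(x)\,\E_{n\in[N]}e(tP(n))g(S^{Q(n)}x).
\]
This converges almost everywhere by Theorem~\ref{thm:one}, applied on $X\times\T$ to the rotation by $t$, the map $S$ and the function $g(x)e(z)$. So $\mathcal V$ contains the eigenfunctions of $T$.

If $\sigma_{F,T}$ is supported on some $E_l$, then $\sum_j\|A_{N_j}(F,g)\|_{L^1(\mu)}<\infty$ by Lemma~\ref{lem:decay}, and again $F\in\mathcal V$.

The measure $\sigma^{\rm c}_{f,T}$ is carried by $\bigcup_lE_l$. Hence $f$ lies in the closed span of these two kinds of functions, and $f\in\mathcal V$. Finally, for $N_j\le N<N_{j+1}$,
\[
|A_N(f,g)-A_{N_j}(f,g)|\le2\|f\|_{L^\infty(\mu)}(N_{j+1}/N_j-1).
\]
Letting $\lambda\downarrow1$ along a sequence finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:weyl}}
For $f,g:\Z_M^2\to\C$, define
\begin{equation}\label{eq:cyclic}
A(f,g)(x,y)=\E_{n\in[N]}f(x+P(n),y)\,g(x,y+Q(n)).
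\end{equation}

\begin{thm}\label{thm:weyl}
Let $P,Q$ be as in Theorem~\ref{thm:main}. There is $C_1\ge1$ such that the following holds. Let $0<\delta<1/3$, $K_1=\exp(C_1(\log(1/\delta))^{C_1})$, $N\ge K_1$, and
\[
\mathfrak M=\{t\in\T:\|qt\|\le K_1/N\text{ for some integer }1\le q\le K_1\}.
\]
If $g:\Z_M^2\to\C$ is $1$-bounded, and $f:\Z_M^2\to\C$ satisfies $\widehat f(\xi,\eta)=0$ whenever $\xi/M\in\mathfrak M$, then
\[
\|A(f,g)\|_1\le\delta\|f\|_2.
\]
\end{thm}

In the rest of the paper $\delta\in(0,1/3)$ is fixed, and $K$ stands for a quantity $\exp(C(\log(1/\delta))^C)$ whose constant $C$ may change from one occurrence to the next. In each statement, the constants in the conclusion and in the requirement $N\ge K$ depend on those in the other hypotheses. Note that $K^{(\log K)^{O(1)}}$ is again bounded by a quantity of this form.

For a list $v=(v_1,\ldots,v_r)$ with entries in $\{\ea,\eb\}$ and for $h\in\Z_M^r$, put $h\cdot v=\sum_ih_iv_i$ and
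\[
\Delta_hF(u)=\prod_{\omega\in\{0,1\}^r}\mathcal C^{r-|\omega|}F\Bigl(u+\sum_i\omega_ih_iv_i\Bigr)\qquad(u\in\Z_M^2).
\]
For $r\ge1$, the {\bf box norm} along $v$ is given by $\|F\|_v^{2^r}=\E_{h,u}\Delta_hF(u)$. It does not depend on the order of the list.

\medskip
\noindent\textbf{Proof strategy for Theorem~\ref{thm:weyl}.}
If $A(f,g)$ is large, then it has a large box norm in which $\ea$ and $\eb$ are repeated many times. We remove the repetitions one at a time. The functions that detect the norm $\|\cdot\|_{\ea,\eb,\eb}$ have the form $a(x)b(y)e_M(\theta(x)y)$. Proposition~\ref{prop:freq} shows that such a function correlates with $A(f,g)$ only if $\theta$ is often constant. This gives Proposition~\ref{prop:box}: the norm $\|A(f,g)\|_{\ea,\eb}$ is large. So $A(f,g)$ correlates with a product $a(x)b(y)$, and that correlation is governed by an ordinary Weyl sum.

These steps need bounded functions, whereas $f$ is only controlled in $L^2$. To bridge the gap, we apply the operator $f\mapsto A(f,g)$ and its adjoint several times. This makes $f$ bounded, and Proposition~\ref{prop:stable} shows that it creates no large correlation with products.

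\subsection{Variable frequencies}
\begin{prop}\label{prop:freq}
Let $N\ge K$. Let $f,g:\Z_M^2\to\C$ and $a,b:\Z_M\to\C$ be $1$-bounded, and let $\theta:\Z_M\to\Z_M$. If
\begin{equation}\label{eq:freq}
\bigl|\E_{x,y}\,a(x)b(y)e_M(\theta(x)y)\,A(f,g)(x,y)\bigr|\ge1/K,
\end{equation}
then $\theta$ is constant on a subset of $E=\{x:a(x)\ne0\}$ with at least $M/K$ elements.
\end{prop}
\begin{proof}
We argue in three steps.

\medskip
\noindent\textbf{Step 1. Reduction to one variable.}
Put $F(x,y)=b(y)f(x,y)$ and $G(x,y)=a(x)e_M(\theta(x)y)g(x,y)$. After the substitution $y\mapsto y-Q(n)$, the average in \eqref{eq:freq} becomes
\[
\E_{x,y}G(x,y)\,\E_{n\in[N]}e_M(-\theta(x)Q(n))F(x+P(n),y-Q(n)).
\]
Expand $F=\sum_\xi F_\xi(x)e_M(\xi y)$ and $G=\sum_\xi G_\xi(x)e_M(-\xi y)$. The last display equals $\sum_\xi\E_xG_\xi(x)\mathcal T_\xi F_\xi(x)$, where
\[
\mathcal T_\xi u(x)=1_E(x)\,\E_{n\in[N]}e_M\bigl(-(\theta(x)+\xi)Q(n)\bigr)u(x+P(n)).
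\]
Since $\sum_\xi\|G_\xi\|_2\|F_\xi\|_2\le1$, some $\mathcal T=\mathcal T_\xi$ has norm at least $1/K$ on $L^2(\Z_M)$. Fix this $\xi$, put $\vartheta=-\theta-\xi$, and choose $u,w$ of unit $L^2$ norm with $|\E_xw\,\mathcal Tu|\ge1/K$.

Let $p>2$ be as in Lemma~\ref{lem:sums}(iii), and let $p'$ be its conjugate exponent. The parts of $u$ and $w$ that exceed $\lambda$ in modulus have $L^{p'}$ norm at most $\lambda^{1-2/p'}$. By H\"older's inequality and Lemma~\ref{lem:sums}(iii), deleting them changes $\E_xw\,\mathcal Tu$ by $O(\lambda^{1-2/p'})$. Taking $\lambda=K$ and rescaling, we may assume that $u$ and $w$ are $1$-bounded, and that $w$ vanishes outside $E$.

\medskip
\noindent\textbf{Step 2. Replacing $u$ by a nilsequence.}
Define the $1$-bounded function
\[
W(z)=\E_{n\in[N]}w(z-P(n))\,e_M\bigl(\vartheta(z-P(n))Q(n)\bigr).
\]
It satisfies $\E_xw\,\mathcal Tu'=\E_zWu'$ for every $u'$. In particular, $\|W\|_2\ge1/K$.

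Since $M>d$ is prime, for each $j\le d$ the forms $(m+ln)^j$, $0\le l\le j$, span the binary forms of degree $j$ over $\Z_M$. Hence there are $Q_0,\ldots,Q_d\in\Z_M[t]$ with $Q(n)=\sum_{l=0}^dQ_l(m+ln)$. Put $H_l(x,t)=e_M(\vartheta(x)Q_l(t))$ for $l\ge1$, and $H_0(x,t)=w(x)e_M(\vartheta(x)Q_0(t))$. Then
\[
\|W\|_2^2=\E_{z,m\in\Z_M}\E_{n\in[N]}\overline{W(z)}\prod_{l=0}^dH_l(z-P(n),m+ln).
\]
The polynomials $(-P(n),ln)$ all have leading coefficient $-\alpha\ea$. Lemma~\ref{lem:cyclic} therefore gives $\|W\|_{U^s(\Z_M)}\ge1/K$ for some $2\le s\lesssim1$, where $U^s$ is the Gowers norm.

Split $[M]$ into three intervals of length less than $M/2$. For one of them, say $J$, we have $\|W1_J\|_{U^s(\Z_M)}\ge1/K$. A cube in $\Z_M$ with all vertices in $J$ is a cube in $\Z$, so $\|W1_J\|_{U^s[M]}\ge1/K$. By Theorem~\ref{thm:LSS}, there is a $1$-bounded admissible nilsequence $\psi$ with
\[
|\E_xw\,\mathcal T(\psi1_J)|=|\E_zW\psi1_J|\ge1/K.
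\]

\medskip
\noindent\textbf{Step 3. Counting the frequencies.}
For at least $M/K$ points $x\in E$ we have $|\mathcal T(\psi1_J)(x)|\ge1/K$. Fix such an $x$. The set of $n\in[N]$ with $x+P(n)\in J+M\Z$ is a union of $O(1)$ intervals $I$, for each of which $x'+P(I)\subset J$ for some integer $x'\equiv x\pmod M$. One of them contributes at least $1/K$. So $\vartheta(x)$ belongs to the set $\Theta(\psi,1/K)$ of Lemma~\ref{lem:count}. That set does not depend on $x$ and has at most $K$ elements. The pigeonhole principle completes the proof.
\end{proof}

\subsection{Degree lowering}
\begin{prop}\label{prop:box}
Let $N\ge K$, let $f,g:\Z_M^2\to\C$ be $1$-bounded, and put $D=A(f,g)$. If $\|D\|_2\ge1/K$, then $\|D\|_{\ea,\eb}\ge1/K$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem:cyclic} to $\|D\|_2^2=\E_u\overline{D(u)}A(f,g)(u)$. It shows that $D$ has box norm at least $1/K$ along a list of bounded length containing both $\ea$ and $\eb$. The two coordinates play symmetric roles. So it suffices to prove that, for any list $v$ of length $0\le r\lesssim1$,
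\begin{equation}\label{eq:lower}
\|D\|_{v,\ea,\eb,\eb}\ge1/K\quad\Longrightarrow\quad\|D\|_{v,\ea,\eb}\ge1/K.
\end{equation}
We do this in three steps. Write $U_h=\Delta_hD$ for $h\in\Z_M^r$, and put
\[
\epsilon=\|D\|_{v,\ea,\eb,\eb}^{2^{r+3}}=\E_h\|U_h\|_{\ea,\eb,\eb}^8\ge1/K.
\]

\medskip
\noindent\textbf{Step 1. An elementary inverse theorem.}
For any $1$-bounded $U$,
\[
\|U\|_{\ea,\eb,\eb}^8=\E_{x,x'}\bigl\|U(x,\cdot)\overline{U(x',\cdot)}\bigr\|_{U^2(\Z_M)}^4
\le\E_{x,x'}\max_{\theta\in\Z_M}\bigl|\E_yU(x,y)\overline{U(x',y)}e_M(\theta y)\bigr|.
\]
Choosing the best $x'$ for each $h$, we obtain $1$-bounded functions $b_h$ and maps $\theta_h:\Z_M\to\Z_M$ such that
\[
c_h(x)=\E_yU_h(x,y)b_h(y)e_M(\theta_h(x)y)
\]
satisfies $\E_{h,x}|c_h(x)|\ge\epsilon$. Let $Z_h=\{x:|c_h(x)|\ge\epsilon/2\}$. Put $a_h=\overline{c_h}/|c_h|$ on $Z_h$, and $a_h=0$ elsewhere. With $\chi_h(x,y)=a_h(x)b_h(y)e_M(\theta_h(x)y)$, we have
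\begin{equation}\label{eq:corr}
\E_{h,u}U_h(u)\chi_h(u)\ge\epsilon/2.
\end{equation}

\medskip
\noindent\textbf{Step 2. Moving the differences to $f$ and $g$.}
Apart from $D(u+h\cdot v)$, every factor of $U_h(u)$ is independent of some $h_i$. Expand this one factor as an average over $n$. Then apply Lemma~\ref{lem:CS} to \eqref{eq:corr}, with $z=(u,n)$ and
\[
\Phi(h,z)=f(u+h\cdot v+P(n)\ea)\,g(u+h\cdot v+Q(n)\eb)\,\chi_h(u).
\]
Writing $\mathbf h=(h^0,h^1)$, we get
\[
\E_{\mathbf h}\bigl|\E_u\chi_{\mathbf h}(u)A(f_{\mathbf h},g_{\mathbf h})(u)\bigr|\ge1/K,
\qquad\chi_{\mathbf h}=\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}\chi_{h^\omega},
\]
for some $1$-bounded $f_{\mathbf h},g_{\mathbf h}$. The function $\chi_{\mathbf h}$ has the form $a(x)b(y)e_M(\theta_{\mathbf h}(x)y)$, where $a$ vanishes outside $Z_{h^0}$ and
\[
\theta_{\mathbf h}=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\theta_{h^\omega}.
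\]
By Proposition~\ref{prop:freq}, for a proportion at least $1/K$ of the pairs $\mathbf h$, the map $\theta_{\mathbf h}$ is constant on a subset of $Z_{h^0}$ with at least $M/K$ elements.

\medskip
\noindent\textbf{Step 3. Removing the phase.}
Fix $h^1$ so that the last assertion holds for a proportion at least $1/K$ of the values $h=h^0$. Define
\[
\tau_h=-\sum_{\omega\ne0}(-1)^{|\omega|}\theta_{h^\omega},\qquad
V_h(x,y)=U_h(x,y)e_M(\tau_h(x)y).
\]
For each of these $h$, there are $k\in\Z_M$ and $Z\subset Z_h$ with $|Z|\ge M/K$ such that $\theta_h=\tau_h+k$ on $Z$. Hence
\[
\E_{x,y}V_h(x,y)\cdot1_Z(x)a_h(x)\cdot b_h(y)e_M(ky)=\E_x1_Z(x)|c_h(x)|\ge1/K.
\]
Two applications of Cauchy--Schwarz give $\|V_h\|_{\ea,\eb}\ge1/K$. Thus
\[
\E_h\E_{x,x',y,y'}V_h(x,y)\overline{V_h(x',y)}\,\overline{V_h(x,y')}V_h(x',y')\ge1/K.
\]
Each summand of $\tau_h$ is independent of some $h_i$. So the only factors here that may depend on every $h_i$ are the four values of $D(\cdot+h\cdot v)$. Apply Lemma~\ref{lem:CS} with $z=(x,x',y,y')$, taking for $\Phi$ the product of these four factors. The result is
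\[
\|D\|_{v,\ea,\eb}^{2^{r+2}}
=\E_{h^0,h^1}\Bigl\|\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}D(\cdot+h^\omega\cdot v)\Bigr\|_{\ea,\eb}^4\ge1/K.
\]
This proves \eqref{eq:lower}.
\end{proof}

\subsection{Correlation with products}
Fix a $1$-bounded $g$ and write $\A f=A(f,g)$. The operator $\A$ is a contraction of $L^2(\Z_M^2)$, and it commutes with multiplication by functions of $y$. Call $a(x)b(y)$ a {\bf normalized product} if $\|a\|_2\le1$ and $\|b\|_\infty\le1$. Let $\|F\|_*$ be the supremum of $|\langle F,\pi\rangle|$ over normalized products $\pi$.

For a normalized product $\pi=a(x)b(y)$, direct computation gives $\A^*\pi=b(y)u(x,y)$, where
\begin{equation}\label{eq:adj}
u(x,y)=\E_{n\in[N]}(a\overline g)(x-P(n),y+Q(n)),\qquad
\widehat u(\xi,\eta)=\widehat{a\overline g}(\xi,\eta)\,\overline{\mathfrak m(\xi,\eta)},
\end{equation}
and $\mathfrak m(\xi,\eta)=\E_{n\in[N]}e_M(\xi P(n)-\eta Q(n))$. Note that $\|a\overline g\|_2\le1$.

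\begin{prop}\label{prop:stable}
There is $c>0$ such that $\|\A\A^*F\|_*\lesssim\|F\|_*^c$ whenever $\|F\|_2\le1$.
\end{prop}
\begin{proof}
Let $0<\epsilon<1/2$, and let $\pi$ and $u$ be as above. We claim that $\A\A^*\pi$ is within $3\epsilon$ in $L^2$ of a sum of $\epsilon^{-O(1)}$ normalized products. Since $\A\A^*$ is self-adjoint, the claim gives
\[
\|\A\A^*F\|_*\le\epsilon^{-O(1)}\|F\|_*+3\epsilon,
\]
and the proposition follows by optimizing $\epsilon$.

Let $\rho_1,\ldots,\rho_L$, with $L\le\epsilon^{-O(1)}$, be the polynomials of Lemma~\ref{lem:sums}(ii). Assign each $(\xi,\eta)$ with $|\mathfrak m(\xi,\eta)|\ge\epsilon$ to one index $j$ such that
\[
|e_M(\xi P(n)-\eta Q(n))-e(\rho_j(n))|\le\epsilon\qquad(n\in[N]).
\]
Let $u_j$ be the part of the Fourier expansion of $u$ assigned to $j$. By \eqref{eq:adj}, $\|u-\sum_ju_j\|_2\le\epsilon$. By Plancherel's theorem, for each $n\in[N]$,
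\[
\Bigl\|\sum_ju_j(x+P(n),y)-\sum_je(\rho_j(n))\,u_j(x,y+Q(n))\Bigr\|_2\le\epsilon.
\]
Hence $\A\A^*\pi=b\,\A u$ is within $2\epsilon$ of
\[
b(y)\sum_{j=1}^L\E_{n\in[N]}e(\rho_j(n))\,(u_jg)(x,y+Q(n)).
\]
The $j$th average is obtained from $u_jg$, which has $L^2$ norm at most $1$, by the Fourier multiplier $\eta\mapsto\E_ne(\rho_j(n))e_M(\eta Q(n))$ in the variable $y$. By Lemma~\ref{lem:sums}(i), this multiplier exceeds $\epsilon/L$ in modulus at no more than $\epsilon^{-O(1)}$ frequencies. So the $j$th average is within $\epsilon/L$ of a sum of $\epsilon^{-O(1)}$ functions $a'(x)e_M(\eta y)$ with $\|a'\|_2\le1$. Summing over $j$ proves the claim.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:weyl}}
Write $f(x,y)=\varrho(y)f_0(x,y)$, where $\varrho(y)=\|f(\cdot,y)\|_2$ and $f_0(\cdot,y)=0$ when $\varrho(y)=0$. Then $f_0$ satisfies the same Fourier condition as $f$, and $\|\A f\|_1\le\|f\|_2\|\A f_0\|_2$. Suppose, for a contradiction, that $\|\A f_0\|_2>\delta$.

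Let $m$ be the integer of Lemma~\ref{lem:sums}(iii), and put
\[
f_1=(\A^*\A)^mf_0,\qquad D=\A f_1=(\A\A^*)^m\A f_0.
\]
For each $y$, the operator $\A$ is dominated by the average along $P$ in the variable $x$, and $\|f_0(\cdot,y)\|_2\le1$. So Lemma~\ref{lem:sums}(iii) gives $\|f_1\|_\infty\lesssim1$. By the spectral theorem for $\A^*\A$ and H\"older's inequality,
\[
\|D\|_2^2=\langle(\A^*\A)^{2m+1}f_0,f_0\rangle\ge\langle\A^*\A f_0,f_0\rangle^{2m+1}\ge\delta^{4m+2}.
\]
If $C_1$ is large, Proposition~\ref{prop:box} applies and gives $\|D\|_{\ea,\eb}\ge1/K$. Fixing $x',y'$ in
\[
\|D\|_{\ea,\eb}^4=\E_{x,x',y,y'}D(x,y)\overline{D(x',y)}\,\overline{D(x,y')}D(x',y'),
\]
we conclude that $\|D\|_*\ge1/K$.

Now let $\kappa$ be the maximum of $|\mathfrak m(\xi,\eta)|$ over all $\eta$ and all $\xi$ with $\xi/M\notin\mathfrak M$. Multiplication by a function of $y$ preserves the Fourier condition on $f_0$. Hence, by \eqref{eq:adj}, every normalized product $\pi$ satisfies
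\[
|\langle\A f_0,\pi\rangle|=|\langle\overline bf_0,u\rangle|\le\kappa.
\]
Thus $\|\A f_0\|_*\le\kappa$, and $m$ applications of Proposition~\ref{prop:stable} give $\|D\|_*\lesssim\kappa^c$. Therefore $\kappa\ge1/K$.

Let $(\xi,\eta)$ attain the maximum, and denote the coefficients of $P,Q$ by $P_j,Q_j$. Lemma~\ref{lem:weyl} gives $1\le q\le K$ with
\[
\|q(\xi P_j-\eta Q_j)/M\|\le K/N\qquad(1\le j\le d).
\]
Since $P$ and $Q$ are not proportional, $\Delta=\alpha Q_j-\beta P_j$ is non-zero for some $j$. Eliminating $\eta$ between the inequalities for $j$ and $d$, we get $\|q\Delta\xi/M\|\le K/N$. None of the quantities $K$ depends on $C_1$. So $\xi/M\in\mathfrak M$ if $C_1$ is large, which is a contradiction. This proves Theorem~\ref{thm:weyl}.\hfill$\square$

\appendix
\section{Exponential sums}
\begin{lemma}\label{lem:weyl}
$($\cite[Proposition 4.3]{GT}$)$ Let $\phi$ be a real polynomial of degree $O(1)$, and let $0<\epsilon<1/2$. If $|\E_{n\in[N]}e(\phi(n))|\ge\epsilon$, then $\|q\phi\|_{[N]}\le\epsilon^{-O(1)}$ for some integer $1\le q\le\epsilon^{-O(1)}$.
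\end{lemma}

\begin{lemma}\label{lem:sums}
Let $0<\epsilon<1/2$.
\begin{itemize}
\item[(i)] For any real polynomial $\rho$ of degree at most $d$, there are at most $\epsilon^{-O(1)}$ elements $\xi\in\Z_M$ with $|\E_{n\in[N]}e(\rho(n))e_M(\xi P(n))|\ge\epsilon$. The same holds for $Q$.
\item[(ii)] There are real polynomials $\rho_1,\ldots,\rho_L$ of degree at most $d$, with $L\le\epsilon^{-O(1)}$, having the following property. If $\deg\rho\le d$, $\rho(0)=0$ and $|\E_{n\in[N]}e(\rho(n))|\ge\epsilon$, then $|e(\rho)-e(\rho_j)|\le\epsilon$ on $[N]$ for some $j$.
\item[(iii)] Let $\mathcal Mu(x)=\E_{n\in[N]}u(x+P(n))$ on $\Z_M$. There are $m\in\N$ and $p>2$, depending only on $P$, such that
\[
\|\mathcal Mu\|_p+\|\mathcal M^*u\|_p+\|(\mathcal M^*\mathcal M)^mu\|_\infty\lesssim\|u\|_2.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $t$ be the coefficient of $n^d$ in $\rho$. Lemma~\ref{lem:weyl} gives $\|q(t+\alpha\xi/M)\|\le\epsilon^{-O(1)}/M$ for some $q\le\epsilon^{-O(1)}$. So $\xi/M$ lies in one of $\epsilon^{-O(1)}$ fixed arcs of length $\epsilon^{-O(1)}/M$.

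(ii) By Lemma~\ref{lem:weyl}, the coefficient of $n^j$ in $\rho$ is a multiple of $1/q$ plus an error of size at most $\epsilon^{-O(1)}N^{-j}$. Round this error to a multiple of $\epsilon N^{-j}/(10d)$. Modulo $\Z[n]$, only $\epsilon^{-O(1)}$ polynomials arise.

(iii) Let $\mathfrak n(\xi)=\E_{n\in[N]}e_M(\xi P(n))$. By (i) and a dyadic decomposition, $\sum_\xi|\mathfrak n(\xi)|^{2m}\lesssim1$ for some $m\ge2$. This bounds the third term. The Hausdorff--Young and H\"older inequalities bound the first two, with $1/p=1/2-1/(2m)$.
\end{proof}

\begin{lemma}\label{lem:compose}
Let $\phi$ be a real polynomial of degree $O(1)$, let $t\in\R$, and let $x,n_0$ be integers with $|x|\lesssim M$ and $|n_0|\le N$. Put $\rho(n)=\phi(x+P(n))+tQ(n)$, and suppose that $\|\rho(n_0+\cdot)\|_{[N]}\le L$. Then, for some integer $1\le q\lesssim1$,
\[
\|q(\alpha\phi_1+\beta t)\|\lesssim L/M,\qquad\|q\phi_j\|\lesssim L/M^j\quad(j\ge2).
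\]
\end{lemma}
\begin{proof}
The binomial theorem gives $\|\rho\|_{[N]}\lesssim L$. Write $\phi(x+z)=\sum_j\phi'_jz^j$. For $j\ge1$, the coefficient of $n^{dj}$ in $\rho$ is $\alpha^j\phi'_j+\beta t1_{j=1}$ plus a combination of the $\phi'_i$, $i>j$, with bounded integer coefficients. Downward induction on $j$ proves the two bounds with $\phi'_j$ in place of $\phi_j$. Since $\phi_j=\sum_{i\ge j}\binom ij(-x)^{i-j}\phi'_i$, they also hold for $\phi_j$.
\end{proof}

\section{Box norms}
For $h^0,h^1\in\Z_M^r$ and $\omega\in\{0,1\}^r$, write $h^\omega=(h_1^{\omega_1},\ldots,h_r^{\omega_r})$. The next lemma is the standard result of applying Cauchy--Schwarz once for each variable $h_i$.

\begin{lemma}\label{lem:CS}
Let $z$ range over a finite set and let $r\ge0$. Let $\Phi,B_1,\ldots,B_r$ be $1$-bounded functions of $(h,z)$, with $B_i$ independent of $h_i$. Then
\[
\Bigl|\E_{h,z}\Phi\prod_{i=1}^rB_i\Bigr|^{2^r}\le\E_{h^0,h^1}\Bigl|\E_z\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}\Phi(h^\omega,z)\Bigr|.
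\]
\end{lemma}

Now fix $\mathbf P_1,\ldots,\mathbf P_\ell\in\Z[n]^2$ of degree $d$ whose pairwise differences are non-constant. In this appendix, constants may also depend on these polynomials.

\begin{thm}\label{thm:KKL}
$(${\em a special case of the main theorem of} \cite{KKL1}$)$ There is a list $\mathbf b_1,\ldots,\mathbf b_r$, made of the leading coefficients of the $\mathbf P_j$ with repetitions, such that the following holds. Let $0<\epsilon<1/2$ and $N\ge\epsilon^{-C}$. Let $F_0,\ldots,F_\ell:\Z^2\to\C$ be $1$-bounded and supported in a square of side $O(N^d)$. If
\[
\Bigl|\sum_u\E_{n\in[N]}F_0(u)\prod_{j=1}^\ell F_j(u+\mathbf P_j(n))\Bigr|\ge\epsilon N^{2d},
\]
then, for some integer $L$ with $\epsilon^CN^d\le L\lesssim N^d$,
\begin{equation}\label{eq:local}
\sum_u\E_{h^0,h^1\in\{-L,\ldots,L\}^r}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}F_0\Bigl(u+\sum_ih_i^{\omega_i}\mathbf b_i\Bigr)\ge\epsilon^CN^{2d}.
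\end{equation}
\end{thm}

\begin{lemma}\label{lem:cyclic}
Suppose that the leading coefficient of $\mathbf P_j$ is a multiple of $w_j\in\{\ea,\eb\}$. Let $N\ge K$, and let $F_0,\ldots,F_\ell:\Z_M^2\to\C$ be $1$-bounded with
\[
\Bigl|\E_u\E_{n\in[N]}F_0(u)\prod_{j=1}^\ell F_j(u+\mathbf P_j(n))\Bigr|\ge1/K.
\]
Then $\|F_0\|_v\ge1/K$ for a list $v$ of bounded length, made of the $w_j$ with repetitions.
\end{lemma}
\begin{proof}
Lift the functions periodically to $\Z^2$. Restrict $F_0$ to $[M]^2$ and the others to a larger square. Theorem~\ref{thm:KKL} gives \eqref{eq:local} for $F_01_{[M]^2}$, with $\epsilon=1/K$. Its left side is unchanged on passing to $\Z_{M'}^2$, where $M'\lesssim M$ is a sufficiently large multiple of $M$.

For $G:\Z_{M'}\to\C$ and a fixed non-zero integer $k$, Plancherel's theorem gives
\[
\bigl\|\E_{|h|\le L}G(\cdot+kh)\bigr\|_2^2\le K\max_\xi|\widehat G(\xi)|^2\le K\|G\|_{U^2(\Z_{M'})}^2.
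\]
Using this and Cauchy--Schwarz, replace each direction $\mathbf b_i$ in turn by two copies of the corresponding $w_j$, with shifts ranging over all of $\Z_{M'}$. We obtain $\|F_01_{[M]^2}\|_v\ge1/K$ on $\Z_{M'}^2$, for a list $v$ of length $2r$.

This norm is dominated by the $L^{4^r}$ norm, and it is invariant under multiplication by characters. Convolve $1_{[M]^2}$ with the uniform measure on a square of side $M/K$. This approximates it in $L^{4^r}$, to any prescribed accuracy $1/K$, by a combination of characters whose coefficients have absolute sum at most $K$. By the triangle inequality, $\|F_0\|_v\ge1/K$ on $\Z_{M'}^2$. By periodicity, this is also the norm on $\Z_M^2$.
\end{proof}

\section{Nilsequences along a polynomial}
We use the quantitative terminology of \cite{GT,Leng,LSS}. A nilsequence $\psi(z)=F(\mathbf g(z)\Gamma)$ on a filtered nilmanifold $G/\Gamma$ is called {\bf admissible} if its degree is $O(1)$, its dimension is at most $\log K$, and both the complexity of $G/\Gamma$ and the Lipschitz norm of $F$ are at most $K$. Horizontal characters are viewed as homomorphisms $G\to\R$ that map $\Gamma$ into $\Z$.

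If $G$ has step $s$, let $G_{(s)}$ be the last non-trivial term of its lower central series. We say that $F$ is {\bf vertical} with frequency $\zeta$ if $F(zx)=e(\zeta(z))F(x)$ for all $z\in G_{(s)}$, where $\zeta:G_{(s)}\to\R$ is a character of height at most $K$.

The bounds in the following three cited results are singly exponential in a power of the dimension, or quasipolynomial in the correlation. They therefore take the stated form.

\begin{thm}\label{thm:LSS}
$($\cite[Theorem 1.2]{LSS}$)$ Let $2\le s\lesssim1$. If $W:[M]\to\C$ is $1$-bounded and $\|W\|_{U^s[M]}\ge1/K$, then $|\E_{z\in[M]}W(z)\psi(z)|\ge1/K$ for some $1$-bounded admissible $\psi$.
\end{thm}

\begin{thm}\label{thm:Leng}
$($\cite{Leng}; {\em see also} \cite[Section 5]{LSS}$)$ Let $F(\mathbf g(n)\Gamma)$ be admissible of step $s$, with $F$ vertical of frequency $\zeta$. Suppose that $N'\ge K$ and $|\E_{n\in[N']}F(\mathbf g(n)\Gamma)|\ge1/K$. Then there are at most $\dim G$ horizontal characters $\eta_i$, of height at most $K$, such that $\|\eta_i\circ\mathbf g\|_{[N']}\le K$ and $\zeta$ vanishes on all $s$-fold commutators of elements of $\bigcap_i\ker\eta_i$.
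\end{thm}

\begin{lemma}\label{lem:standard}
$($\cite[Appendices A and B]{Leng}$)$ Let $F(\mathbf g(z)\Gamma)$ be admissible.
\begin{itemize}
\item[(i)] Up to any prescribed uniform error $1/K$, the function $F$ is a sum of at most $K$ vertical functions of Lipschitz norm at most $K$.
\item[(ii)] Let $\eta_i$ be at most $\dim G$ horizontal characters of height at most $K$ with $\|\eta_i\circ\mathbf g\|_{[M]}\le K$, and let $G'=\bigcap_i\ker\eta_i$. Then $\mathbf g=\mathbf g_1\mathbf g'\mathbf g_2$ for polynomial sequences with the following properties. The sequence $\mathbf g'$ takes values in $G'$. The sequence $\mathbf g_2(z)\Gamma$ has period at most $K$. For $z\in[M]$, we have $d_G(\mathbf g_1(z),\mathrm{id})\le K$ and $d_G(\mathbf g_1(z),\mathbf g_1(z-1))\le K/M$.

Moreover, the nilmanifolds of $G'$ and of $G'/G'_{(s)}$ have complexity at most $K$, where $G'_{(s)}$ is the $s$th term of the lower central series of $G'$. Passing to these nilmanifolds, or translating by an element within distance $K$ of the identity, multiplies Lipschitz norms by at most $K$.
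\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:count}
For $\psi:\Z\to\C$ and $\epsilon>0$, let $\Theta(\psi,\epsilon)$ be the set of $\theta\in\Z_M$ for which there are an integer $x$ and an interval $I\subset[N]$ with $x+P(I)\subset[M]$ and
\begin{equation}\label{eq:theta}
\Bigl|\sum_{n\in I}e_M(\theta Q(n))\,\psi(x+P(n))\Bigr|\ge\epsilon N.
\end{equation}
If $\psi$ is admissible and $\epsilon\ge1/K$, then $|\Theta(\psi,\epsilon)|\le K$.
\end{lemma}
\begin{proof}
We may assume that $N\ge K$, since otherwise $M\le K$. Write $\psi(z)=F(\mathbf g(z)\Gamma)$, and use induction on the step $s$ of $G$. By Lemma~\ref{lem:standard}(i), we may assume that $F$ is vertical, with frequency $\zeta$. Note that \eqref{eq:theta} forces $|I|\ge N/K$ and $|x|\lesssim M$. We write $I=n_0+[N']$.

\medskip
\noindent\textbf{Step 1. The abelian case.}
If $s=1$, then $\psi$ is a multiple of $e(\phi(z))$ for a real polynomial $\phi$ of degree $O(1)$. For $\theta\in\Theta(\psi,\epsilon)$, Lemmas~\ref{lem:weyl} and~\ref{lem:compose} give $1\le q\le K$ with
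\[
\|q(\alpha\phi_1+\beta\theta/M)\|\le K/M.
\]
At most $K$ elements $\theta$ satisfy such an inequality.

\medskip
\noindent\textbf{Step 2. Horizontal characters that do not involve $\theta$.}
Let $s\ge2$. We may assume that \eqref{eq:theta} holds for some triple $(\theta,x,I)$; fix one. The sequence
\[
n\longmapsto\bigl(\mathbf g(x+P(n_0+n)),\ \theta Q(n_0+n)/M\bigr)\in G\times\R
\]
is polynomial for the filtration whose $j$th term is $G_{\lceil j/d\rceil}\times\R$ for $j\le d$, and $G_{\lceil j/d\rceil}\times\{0\}$ for $j>d$. The function $(w\Gamma,t)\mapsto F(w\Gamma)e(t)$ is vertical with frequency $\zeta$. Theorem~\ref{thm:Leng} provides horizontal characters $(w,t)\mapsto\eta_i(w)+k_it$ of $G\times\R$.

If all the integers $k_i$ vanish, keep the characters $\eta_i$. Otherwise assume that $k_1\ne0$, and replace $\eta_i$ by $k_1\eta_i-k_i\eta_1$. In both cases, the common kernel $G'$ of the resulting characters is the projection to $G$ of the common kernel in $G\times\R$. Since $s\ge2$ and $\R$ is central, $\zeta$ vanishes on $G'_{(s)}$. The resulting characters, still denoted by $\eta_i$, satisfy
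\[
\|\eta_i\circ\mathbf g(x+P(n_0+\cdot))\|_{[N]}\le K.
\]
Apply Lemma~\ref{lem:compose} with $t=0$. After multiplying each $\eta_i$ by a bounded non-zero integer, which does not change $G'$, we get $\|\eta_i\circ\mathbf g\|_{[M]}\le K$.

\medskip
\noindent\textbf{Step 3. Lowering the step.}
Factor $\mathbf g$ by Lemma~\ref{lem:standard}(ii). Partition $[M]$ into at most $K$ arithmetic progressions $J$, of common difference $q\le K$, on each of which $\mathbf g_2(z)\Gamma$ is constant and $\mathbf g_1(z)$ varies by a sufficiently small amount $1/K$. For each $J$ there are then $w_1,w_2\in G$, within distance $K$ of the identity, such that $|\psi-\psi_J|\le\epsilon/2$ on $J$, where
\[
\psi_J(z)=F\bigl(w_1w_2\cdot w_2^{-1}\mathbf g'(z)w_2\,\Gamma\bigr).
\]
The subgroup $G'$ is normal, so $w_2^{-1}\mathbf g'w_2$ is a polynomial sequence in $G'$. The function $F(w_1w_2\,\cdot)$ is invariant under $G'_{(s)}$. Hence $\psi_J$ is admissible of step at most $s-1$. The same is true of $\psi_{J,k}(z)=\psi_J(z)e(kz/q)$ for $k\in[q]$.

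Now take an arbitrary $\theta\in\Theta(\psi,\epsilon)$, with its own $x$ and $I$. In \eqref{eq:theta}, replace $\psi$ by $\sum_J1_J\psi_J$, at a cost of $\epsilon N/2$. Write $1_J$ as the indicator of an interval times an average of characters modulo $q$. The condition that $x+P(n)$ lies in an interval cuts $I$ into $O(1)$ intervals. Therefore
\[
\Theta(\psi,\epsilon)\subset\bigcup_J\bigcup_{k\in[q]}\Theta(\psi_{J,k},1/K).
\]
The union has at most $K$ terms, and the induction hypothesis applies to each. This proves the lemma.
\end{proof}

\end{document}
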